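\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\newtheorem{coralph}[thmalph]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{fact}[lem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lem]{Definition}
\newtheorem{exm}[lem]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
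\newcommand{\cX}{\mathcal{X}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\PR}{\operatorname{pr}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\intg}{\mathrm{int}}

\title{Geometry of coadjoint orbits and branching laws for complex algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The orbit method predicts that restricted and induced representations decompose according to the projection of coadjoint orbits. For nilpotent groups this is a theorem of Kirillov, Corwin and Greenleaf. We prove it for representations attached to polarizable orbits of an arbitrary complex linear algebraic group, and for arbitrary algebraic subgroups. Neither group need be reductive or solvable, and there is no hypothesis of temperedness, properness or finite multiplicity.

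More precisely, every representation induced from a unitary character of an algebraic subgroup is a direct integral, over the integral orbits of its phase space, of representations induced from polarizations. The proof combines a positive commutator identity, special to complex groups, with a scattering theory for homogeneous spaces that need not be spherical.
\end{abstract}

\section{Introduction}

The orbit method asks for more than a parametrization of unitary representations by coadjoint orbits. It asks that restriction and induction be computed from the orbits as well \cite{Ki}.

Let $H$ be a subgroup of $G$, and let $\pi$ be attached to a coadjoint orbit $\cO^G$. On the side of representations we have the branching law
\[
\pi|_H\simeq\int^{\oplus}_{\widehat H} m_\pi(\nu)\,\nu\,d\nu .
\]
On the side of geometry we have the projection $\PR\colon\g^*\to\h^*$ and the Corwin--Greenleaf number
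\begin{equation}\label{E:cg}
n(\cO^G,\cO^H)=\sharp\bigl((\cO^G\cap\PR^{-1}(\cO^H))/H\bigr).
\end{equation}
For nilpotent groups the two multiplicities agree almost everywhere \cite{CG}. Equivalently, $\pi|_H$ is a direct integral over $\cO^G/H$. Lipsman \cite{Li} proposed this form, and its analogue for induction, as a general principle. See \cite{Fu} for exponential groups.

Outside the solvable case the principle is much less understood. Kobayashi and Nasrin \cite{KN} computed \eqref{E:cg} for scalar holomorphic orbits and symmetric pairs of holomorphic type, and found the classical limit of a known multiplicity-free branching law. They observed that for semisimple groups it is not even clear how functoriality should be formulated. A literal equality is impossible for real groups in general: for compact groups the multiplicities are finite, while \eqref{E:cg} is usually infinite.

In this article we show that functoriality holds exactly for \emph{complex} algebraic groups and their polarizable orbits. Two adjustments are needed. One must count only the orbits that satisfy the Bohr--Sommerfeld integrality condition, and one must allow finite covers of coadjoint orbits. The resulting dictionary is as follows.
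\[
\begin{array}{l|l}
\text{geometry}&\text{unitary representations}\\ \hline
\text{twisted cotangent bundle }M&L^2(X,\cL)\\
\text{integral $G$-orbits in }M&\text{terms of the direct integral (Thm.~\ref{T:A})}\\
M\text{ has a dense orbit}&\text{finite length (Thm.~\ref{T:B})}\\
\text{integral $H$-orbits in }\cO^G&\text{branching law (Cor.~\ref{C:C}, \ref{C:D})}
\end{array}
\]

The closest earlier results concern reductive groups. Explicit branching laws for complex groups go back to Naimark \cite{Na}; see also \cite{MS}. For general homogeneous spaces, Benoist and Kobayashi \cite{BK} characterized temperedness, Maeda and Oshima \cite{MO} studied square integrability, and Harris and Oshima \cite{HO} described the Plancherel support asymptotically by the moment map. For spherical spaces, Kuit and Sayag \cite{KS} determined the most continuous part of $L^2(G/H)$, and noted that it should be all of $L^2(G/H)$ in the complex case. The representations of a general algebraic group were reduced to those of reductive groups by Duflo \cite{Du2}.

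Several of our tools are borrowed. Section \ref{S:red} is Mackey theory in the manner of \cite{Du2}. Scattering towards boundary degenerations is an idea of Bernstein, carried out for spherical spaces in \cite{SV,DKKS}. Its classical counterpart is Knop's invariant collective motion \cite{Kn}. The virial argument and Cook's method come from the theory of Schr\"odinger operators. The main new steps are Proposition \ref{P:virial}, which rules out bound states, and Proposition \ref{P:descent}, which shows without sphericity that all other states reach a degeneration.

\section{Statement of main results}

Groups are complex linear algebraic groups, possibly disconnected, and subgroups are algebraic. We write $G^\circ$ for the identity component, $G_x$ for a stabilizer, and $\g^*$ for the complex dual of $\g$. The differential $d\chi\in\h^*$ of a unitary character $\chi$ of $H$ is defined by
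\[
\chi(\exp Y)=\exp(2i\IM d\chi(Y)).
\]
Induction is unitary.

\subsection{Orbit data and integral points}

\begin{definition}
An \emph{orbit datum} is a conjugacy class of triples $(\xi,S,\sigma)$, where $\xi\in\g^*$, the subgroup $S$ has finite index in $G_\xi$, and $\sigma$ is a unitary character of $S$ with $d\sigma=\xi|_{\g_\xi}$. A \emph{polarization} of the datum is a subgroup $D$ with a unitary character $\delta$ such that
\[
d\delta=\xi|_{\fd},\qquad D_\xi=S,\qquad \delta|_S=\sigma,\qquad
D\cdot\xi\ \text{ is dense in }\ \xi+\fd^\perp .
\]
It is a \emph{Pukanszky} polarization if $D\cdot\xi=\xi+\fd^\perp$.
\end{definition}

Thus a datum is a finite cover $G/S$ of a coadjoint orbit with a prequantum line bundle. The density condition says that $\fd$ is maximal isotropic for $\xi([\cdot,\cdot])$.

A \emph{$G$-space} is a pair $(X,\cL)$. Here $X$ is a smooth $G$-variety whose components are permuted transitively. The Hermitian line bundle $\cL$ is associated, by a unitary character, with an equivariant torsor under a commutative algebraic group. Let $L^2(X,\cL)$ be the space of square integrable $\cL$-valued half-densities. The \emph{phase space} $M$ is the corresponding twisted cotangent bundle, with moment map $\mu\colon M\to\g^*$. For $X=G/H$ and a unitary character $\chi$ of $H$,
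\[
L^2(X,\cL)=\Ind_H^G\chi,\qquad M=G\times_H(d\chi+\h^\perp),\qquad \mu[g,\xi]=g\cdot\xi .
\]
The stabilizer $G_m$ of a point $m\in M$ acts on the fibre of $\cL$ by a character $\chi_m$.

\begin{definition}
Put $\xi=\mu(m)$ and $S=G_mG_\xi^\circ$. The point $m$ is \emph{integral} if $\chi_m$ extends to a unitary character $\sigma$ of $S$ with $d\sigma=\xi|_{\g_\xi}$. Then $(\xi,S,\sigma)$ is the \emph{datum of $m$}.
\end{definition}

The integral points carry a natural measure class. For generic $m$, the maximal tori of $G_{\mu(m)}$ are conjugate to a fixed torus $C$. Conjugating $\mu(m)$ into $(\g^*)^C$ and restricting it to $\fc$ gives a finitely multivalued algebraic map $m\mapsto\lambda(m)\in\fc^*$. The image of its differential is the annihilator of $\fc\cap\g_m$, which is rational and hence locally constant. Therefore a branch of $\lambda$ is generically a submersion to an affine space
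\begin{equation}\label{E:Lambda}
\Lambda=\lambda_0+\Lambda_0\otimes\C,
\end{equation}
where $\Lambda_0$ is a real vector space spanned by characters of $C$.

Integrality forces $2\RE\lambda$ to be a character of $C$. Once $\RE\lambda$ is fixed, the remaining condition is the triviality of a character of a finite group, and this is locally constant. So the integral points of a small dense Zariski open subset of $M$ form a manifold $M_\intg$, on which proper subvarieties are null. We give $M_\intg/G$ the image of the Lebesgue class.

\subsection{The orbital decomposition}

\begin{thmalph}\label{T:A}
Let $(X,\cL)$ be a $G$-space. The datum of almost every $m\in M_\intg/G$ has a polarization $(D_m,\delta_m)$, which can be chosen measurably so that
\begin{equation}\label{E:main}
L^2(X,\cL)\simeq\int^{\oplus}_{M_\intg/G}\Ind_{D_m}^G\delta_m\;dm .
\end{equation}
In particular, for every subgroup $H$ and every unitary character $\chi$ of $H$,
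\[
\Ind_H^G\chi\simeq\int^{\oplus}_{(d\chi+\h^\perp)_\intg/H}\Ind_{D_\xi}^G\delta_\xi\;d\xi .
\]
\end{thmalph}

The next theorem describes the terms.

\begin{thmalph}\label{T:B}
\begin{enumerate}
\item[\rm(1)] A representation induced from a polarization is a finite sum of irreducible representations.
\item[\rm(2)] Each coadjoint orbit gives rise in this way to only finitely many irreducible representations, and each irreducible representation arises from only finitely many orbits.
\item[\rm(3)] If a datum has a Pukanszky polarization, then all its polarizations induce equivalent representations.
\end{enumerate}
\end{thmalph}

It follows that the multiplicities in $L^2(X,\cL)$ are finite almost everywhere if $\mu^{-1}(\cO)/G$ is finite for generic $\cO\subset\mu(M)$. Otherwise they are infinite almost everywhere.

\subsection{Branching laws}

\begin{coralph}\label{C:C}
Let $\pi$ be induced from a polarization of $(\xi,S,\sigma)$, and put $\widetilde\cO=G/S$. For every subgroup $H$ of $G$,
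\[
\pi|_H\simeq\int^{\oplus}_{\widetilde\cO_\intg/H}\Ind_{D_m}^H\delta_m\;dm ,
\]
where integrality and polarizations refer to $H$. Likewise, the induction of $\pi$ to a larger group, and the tensor product of two such representations, decompose over the integral orbits of the symplectic induction of $\widetilde\cO$ and of $\widetilde\cO_1\times\widetilde\cO_2$, respectively.
\end{coralph}

An orbit $\cO$ with connected stabilizers carries at most one datum. If this datum has a Pukanszky polarization, we write $\pi_\cO$ for the induced representation. Let $n_\intg(\cO^G,\cO^H)$ be the number of integral $H$-orbits in \eqref{E:cg}. If $\cO^H$ carries a datum and these $H$-orbits have connected stabilizers, then $n_\intg=n$.

\begin{coralph}\label{C:D}
Suppose that $\pi_{\cO^G}$ is defined, and that $\pi_{\cO^H}$ is defined for almost every orbit in $\PR(\cO^G_\intg)$. Then
\[
\pi_{\cO^G}|_H\simeq\int^{\oplus}n_\intg(\cO^G,\cO^H)\,\pi_{\cO^H}\;d\cO^H .
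\]
The hypotheses hold whenever $G$ and $H$ are connected reductive and $\cO^G$ is a semisimple orbit carrying a datum.
\end{coralph}

\section{Proof of the main theorems}

Call a $G$-space \emph{good} if Theorem \ref{T:A} holds for it. All the choices below are made in standard Borel spaces, subject to analytic conditions. We use the Jankov--von Neumann selection theorem without further mention.

\subsection{Reduction to Jacobi groups}\label{S:red}

\begin{lem}\label{L:orbits}
If the generic $G$-orbits in $X$ are good, then $X$ is good.
\end{lem}

\begin{proof}
After shrinking $X$ there is a smooth geometric quotient $X\to\Sigma$, and $L^2(X,\cL)=\int_\Sigma^\oplus L^2(X_s,\cL)\,ds$. Let $M'$ be the union of the phase spaces of the orbits $X_s$. By hypothesis, \eqref{E:main} holds with $M'$ in place of $M$.

Restriction of covectors is a map $p\colon M\to M'$ that commutes with the moment maps. The group $G_{p(m)}$ acts on the fibre of $p$ by translations, so $G_{p(m)}/G_m$ is a vector group. Hence $p$ respects integrality, data and measure classes. The generic fibre of $M/G\to M'/G$ is an affine space, say of dimension $k$. If $k=0$ we are done.

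Suppose $k>0$. These fibres are isotropic in the symplectic reductions $\mu^{-1}(\cO)/G$, which therefore have dimension at least $2k$. The corresponding spaces for $M'$ then have dimension at least $k$. So $M_\intg/G$ and $M'_\intg/G$ both have non-atomic fibres over the same measured space of data. They are therefore isomorphic over that space, and we transport the polarizations along an isomorphism.
\end{proof}

\begin{lem}\label{L:mackey}
Let $A$ be a normal vector subgroup of $G$, and $\chi$ a unitary character of $H$. Put
\[
\Phi=\{\phi\in\fa^*:\phi=d\chi\text{ on }\fa\cap\h\},
\]
and let $\chi_\phi$ be the character of $H_\phi A$ defined by $\chi$ and $\phi$. If $(G_\phi/H_\phi A,\chi_\phi)$ is a good $G_\phi$-space for generic $\phi$, then $(G/H,\chi)$ is good.
\end{lem}

\begin{proof}
The Fourier transform on $A/(A\cap H)$ gives $\Ind_H^{HA}\chi\simeq L^2(\Phi)$. So $G/H$ and $G\times_{HA}\Phi$ carry the same representation. They also have the same phase space, with the same characters $\chi_m$, because $A/(A\cap H)$ acts simply transitively on the fibres of $T^*\Phi$. By Lemma \ref{L:orbits} it remains to treat the orbits $G/H_\phi A$.

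Let $\xi\in\g^*$ extend $d\chi_\phi$, and put $\xi'=\xi|_{\g_\phi}$. Then $A\cdot\xi=\xi+\g_\phi^\perp$. Hence $\xi\mapsto\xi'$ is a bijection on $H_\phi A$-orbits, and it multiplies stabilizers by $A$. It therefore preserves integrality. A polarization in $G_\phi$ for $\xi'$ contains $A$, and is a polarization in $G$ for $\xi$. Now induce in stages.
\end{proof}

In the same way, goodness passes from $G_1/H$ to $G/H$ when $G_1$ has finite index in $G$.

We argue by induction on $\dim G$, and then on the number of components. Let $A\neq1$ be a normal vector subgroup. In Lemma \ref{L:mackey} the induction hypothesis applies if $G_\phi\ne G$. If $G_\phi=G$, it applies after division by $\ker\phi$, unless $\dim A=1$ and $\phi\neq0$, in which case $A$ is central. A nilpotent Lie algebra whose characteristic abelian ideals have dimension at most one is zero or Heisenberg \cite[4.6.2]{Di}. So only such unipotent radicals remain.

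Finally, $\chi$ factors through a homomorphism from $H$ to a connected commutative group. Adjoin that group to $G$ as a direct factor, and divide by the largest central vector group on which the resulting central character is trivial. We arrive at the following setting.

\begin{quote}
(J) \ $G=R\ltimes N$ with $R$ reductive. The group $N$ is trivial or Heisenberg, and its centre $Z$ is central in $G$; the symplectic space $V=N/Z$ may be zero. A central subgroup $T$, the product of a torus and $Z$, acts freely on the $G$-variety $X$. The unitary character $\chi$ of $T$ is nontrivial on $Z$ if $Z\ne1$.
\end{quote}

The $G$-space to be considered is $X/T$ with the line bundle defined by $\chi$. We write $\cH=L^2(X)_\chi$ and $M=M(X)$.

The symplectic group over $\C$ is simply connected, so the Heisenberg representation extends to the Weil representation $\omega$ of $G$. Every unitary representation with central character $\chi$ has the form $\sigma\otimes\omega$, for a representation $\sigma$ of $R$. Similarly, $\mu(m)$ is $N$-conjugate to a form that vanishes on $V$, and $\lambda(m)$ is the semisimple part of the restriction of this form to $\fr$.

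Let $C\subset B$ be a maximal torus and a Borel subgroup of $R^\circ$, and let $W$ be the Weyl group. Fix an invariant form on $\fr$ that is rational and positive definite on the cocharacters of $C$.

\begin{fact}[Casselman, Zhelobenko; see \cite{Du1,Wa}]\label{F:sub}
Let $\sigma$ be an irreducible unitary representation of $R^\circ$. Its smooth vectors carry a continuous functional $\ell\neq0$ such that
\[
\ell(bv)=\Delta_B(b)^{1/2}\,b^\lambda\,\bar b^{\lambda'}\ell(v)\qquad(b\in B),
\]
where $\Delta_B$ is the modular character and $\lambda-\lambda'$ is a character of $C$. If $\alpha$ is simple and $\langle\lambda,\alpha^\vee\rangle\notin\mathbb Z$, one may replace $(\lambda,\lambda')$ by $(s_\alpha\lambda,s_\alpha\lambda')$. We have $\lambda'\in -W\bar\lambda$, and $W\lambda$ determines $\sigma$ up to finitely many possibilities.
\end{fact}

We call any simultaneous $W$-conjugate of $(\lambda,\lambda')$ a \emph{parameter} of $\sigma\otimes\omega$, and we call $\lambda$ its infinitesimal character. Theorem \ref{T:A} is now reduced to the following statement.

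\begin{prop}\label{P:J}
In the setting {\rm(J)} the $G$-space $X/T$ is good. The constituents of the term at $m$ have infinitesimal characters conjugate into $\lambda(m)+F$, where $F$ is a finite set of rational weights depending only on $[\fr,\fr]$.
\end{prop}

\subsection{A positive commutator}

Let $R$ be connected reductive. In a unitary representation, we let $E\in\fr$ act by the complex linear part of the derived representation. These operators commute with the adjoints of all of them. Choose dual bases $E_i,E^i$, and put $z=\sum E_iE^i$.

Suppose that $\varphi$ is Hermitian, that the commutators $A_i=[E_i,\varphi]$ and all their iterated commutators with the $E_j$ and $E_j^*$ are bounded, and that
\begin{equation}\label{E:harm}
\sum[E^i,A_i]\ \text{ is a scalar.}
\end{equation}
Only the commutators of $\varphi$ will be used. Put $m_{ij}=[E_j^*,A_i]$. The adjoint of \eqref{E:harm} gives $\sum_j[E^{j*},m_{ij}]=0$. Hence
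\[
\Bigl[z^*,\sum A_iE^i\Bigr]=2\sum E^{j*}m_{ij}E^i .
\]
A smooth vector $f$ of an irreducible subrepresentation is an eigenvector of $z$ and $z^*$. So we obtain the virial identity
\begin{equation}\label{E:virial}
\sum_{i,j}\langle m_{ij}E^if,E^jf\rangle=0 .
\end{equation}
We shall use it for two choices of $\varphi$, in each of which $(m_{ij})$ is semidefinite. The second choice needs the following theorem.

\begin{fact}[Ricci--Stein \cite{RS}]\label{F:RS}
On a nilpotent group with dilations, consider a measure with smooth density on a connected, dilation invariant analytic submanifold that is compact modulo dilations. If the measure is dilation invariant and has mean zero, then principal value convolution with it is bounded on $L^2$.
\end{fact}

A representation $\rho$ of a group $P$ is \emph{of Weil type} if it is the product of a unitary character and the pull-back of the Weil representation by an algebraic homomorphism $P\to\Sp(V')\ltimes\mathrm{Heis}(V')$. The matrix coefficients of the Weil representation vanish at infinity modulo the centre. Consequently:
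\begin{equation}\label{E:unip}
\text{a subgroup }\mathbb G_a\subset P\text{ that fixes a nonzero vector of $\rho$ acts trivially.}
\end{equation}

\begin{prop}\label{P:virial}
Let $P$ be a connected subgroup of $R$, and let $\rho$ be of Weil type. Suppose that $\Ind_P^R\rho$ has an irreducible subrepresentation $\pi$. Then $P$ is parabolic, and its unipotent radical acts trivially in $\rho$. Moreover, $V'$ is the sum of a trivial module and the standard modules of distinct symplectic factors of a Levi subgroup.
\end{prop}

\begin{proof}
\emph{Step 1.} We use induction on $\dim V'$. Suppose that $V'$ has a $P$-stable isotropic subspace $I\ne0$. Then $\rho$ is realized on sections over an affine space $I^*$, with fibres $\rho_y$ of Weil type for $I^\perp/I$. For a set of $y$ of positive measure, $\pi$ embeds in $\Ind_{P_y^\circ}^R\rho_y$. For these $y$ the group $P_y^\circ$ is parabolic, so the orbit $Py\subset I^*$ is projective, and hence a point. These $y$ are Zariski dense, and the conclusion for $\rho$ follows from that for the $\rho_y$.

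We may therefore assume that there is no such $I$.

\emph{Step 2.} Let $u$ be a $P$-eigenvector in an irreducible rational $R$-module. Let $v$ be a highest weight vector of the dual module, and $K$ a compact form of $R$. Put
\[
\varphi(g)=\int_K\log|\langle kv,gu\rangle|^2\,dk .
\]
Left translation changes $dk$ into another smooth probability measure on the flag variety, and adds a constant. So each left derivative of $\varphi$ is, up to a constant,
\[
\int_K p(k)\log|\langle kv,gu\rangle|^2\,dk\qquad\text{with}\quad\int_K p=0 .
\]
This depends only on the line $\C gu$. It is bounded, since $\log|\langle kv,u'\rangle|$ is bounded in $L^1(K)$ for unit vectors $u'$. Each function $\log|\langle kv,gu\rangle|^2$ changes only by constants under a Borel subgroup. The Casimir operator therefore takes it to a constant, which gives \eqref{E:harm}.

Here $(m_{ij})$ is, up to sign, the Levi form of $\varphi$. Let $D_u$ be the divisor of $u$ in the flag variety. By the Poincar\'e--Lelong formula, the value of the Levi form on $E\in\fr$ at $g=1$ is the integral over $D_u$, against a positive density, of the squared normal component of $E$. Its kernel thus consists of the $E$ tangent to $D_u$, and so is the stabilizer of $\C u$. The annihilator of the kernel is spanned by conormal vectors of $D_u$. These are nilpotent elements of $\fr\simeq\fr^*$.

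Let $\zeta$ be such a conormal vector. Regard smooth vectors $f$ of $\pi$ as functions on $R$. By \eqref{E:virial}, the function $s\mapsto f(g\exp s\zeta)$ is antiholomorphic for all $g$.

Suppose $\zeta\notin\fp$. Choose a subvariety $\Sigma\subset R$, through a point where $f\neq0$, such that the map $(g,s)\mapsto g\exp(s\zeta)P$ from $\Sigma\times\C$ to $R/P$ is \'etale at that point. This map is generically finite, and its Jacobian $J$ is holomorphic. Hence $J\bar f$ is entire and square integrable in $s$ for almost every $g$. It must vanish, which is a contradiction. So $\zeta\in\fp$. It then kills the vectors $f(g)$, and acts trivially in $\rho$ by \eqref{E:unip}.

Let $\fj$ be the span of these $\zeta$, for all $u$. Then $\fj\subset\fp\cap\fp^\perp$, which is the Lie algebra of the unipotent radical of $P$. Thus $\fj^\perp$ contains a Borel subalgebra. But $\fj^\perp$ is the Lie algebra of the common stabilizer $P_1$ of the lines $\C u$. So $P_1=L_1U_1$ is parabolic, and $\fj$ is the Lie algebra of $U_1$. Since $P$ is the stabilizer of a line in some module, we have $[P_1,P_1]\subset P\subset P_1$.

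Now $\Ind_P^R\rho$ is induced from $\tau=\Ind_{P\cap L_1}^{L_1}\rho$. Parabolic induction is finite-to-one on infinitesimal characters, so $\tau$ has an irreducible subrepresentation. An eigenvector of the centre of $L_1$ has constant norm on the torus $P_1/P$. This forces $P=P_1$.

\emph{Step 3.} We are reduced to the case $P=R$. Then $V'$ is a sum of pairwise inequivalent irreducible symplectic modules. Suppose that one of them, $V_1$, is not the standard module of a symplectic factor. Let $h\in V_1$ have highest weight $\gamma$. Then $2\gamma$ is not a root, so $\langle h,\fr h\rangle=0$. Differentiating along $Rh$ shows that $I=\fr h$ is isotropic.

For $u\in V'$, let $\hat u$ be the complex linear part of its Heisenberg operator. It is a normal operator. Put
\[
\varphi=\int_K\log\bigl|\widehat{kh}\bigr|^2\,dk .
\]
As before, the iterated commutators of $\varphi$ have the form $\int p(k)\log|\widehat{kh}|^2dk$ with $\int p=0$, up to constants. Away from the origin, the Fourier transform of $\log|x|^2$ on $\C$ is a multiple of $|x|^{-2}$. So each such operator is the image in $\rho$ of a kernel as in Fact \ref{F:RS}, carried by the cone $Rh$ in the Heisenberg group. The kernel is invariant under complex dilations, which permute the Heisenberg representations transitively. The operator is therefore bounded.

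The operators $y_i=\widehat{E_ih}$ commute with each other and with $\hat h$, and $[E_i,\log|\hat h|^2]=y_i/\hat h$. We have
\[
\sum E^iE_ih=(\gamma,\gamma+2\rho_B)\,h,\qquad \sum E_ih\otimes E^ih=(\gamma,\gamma)\,h\otimes h,
\]
where $\rho_B$ is the half sum of the positive roots. So \eqref{E:harm} holds, with the \emph{nonzero} scalar $2(\gamma,\rho_B)$.

For Schwartz vectors, $\langle m_{ij}f,f'\rangle$ is a fixed nonzero multiple of the average, over the $K$-translates of $h$, of
\begin{equation}\label{E:trace}
\bigl\langle (y_if)|_{\hat h=0},\,(y_jf')|_{\hat h=0}\bigr\rangle .
\end{equation}
As $m_{ii}$ is bounded, these restrictions extend to all vectors, for almost every translate. Let $f$ be a smooth vector of $\pi$, and approximate it by Schwartz vectors in the smooth topology. By \eqref{E:virial}, the restriction $f|_{\hat h=0}$, which is locally square integrable where $y\ne0$, is annihilated by $\sum y_iE^i$.

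Decompose this restriction over the points $y\in(I/\C h)^*$. The element $\zeta_y=\sum y_iE^i$ is orthogonal to the stabilizer of $\C h$, so it lies in the nilradical of that stabilizer. It fixes $y$, because
\[
y(\zeta_yEh)=(\zeta_y,[\zeta_y,E])=0 .
\]
Hence $\sum y_iE^i$ acts fibre by fibre, through $\zeta_y$.

We claim that $\zeta_y$ acts nontrivially on the fibre for generic $y$. Put $q(v)=\sum\langle E^iv,v\rangle E_i$. If the claim failed, we would have $\langle h,q(v)v\rangle=0$ whenever $\langle h,v\rangle=0$, and likewise for all translates of $h$. A generic hyperplane section of the closed orbit in $\mathbb P(V_1)$ is reduced, so $q(v)v\in\C v$ for all $v\in V_1$. But if $h^-$ is a lowest weight vector and $v=h+h^-$, then $q(v)v$ is a nonzero multiple of $h-h^-$. This proves the claim.

By \eqref{E:unip}, the restrictions of $f$ vanish. By \eqref{E:trace}, $m_{ij}=0$ on $\pi$. Thus $g\mapsto\rho(g)A_i\rho(g)^{-1}|_\pi$ is a bounded holomorphic function on $R$, and hence constant. So $\sum[E^i,A_i]$ vanishes on $\pi$, a contradiction.
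\end{proof}

\subsection{Degenerations}

In this subsection and the next we work in the setting (J), with $G$ connected and $X$ homogeneous.

A \emph{degeneration} is a smooth $G\times\C^\times$-variety $\cX$ with a smooth equivariant function $t\colon\cX\to\C$ such that
\begin{itemize}
\item $t^{-1}(\C^\times)=X\times\C^\times$, where $\C^\times$ acts on the second factor only;
\item $X_0=t^{-1}(0)$ is irreducible, and $T$ acts freely on it.
\end{itemize}
We shrink $X_0$ whenever convenient, so that $\cX$ is determined by a valuation. Two degenerations are \emph{equivalent} if they differ by a twist $(x,t)\mapsto(\tau(t)x,t)$, where $\tau$ is a cocharacter of $T$.

Let $\psi$ be a smooth, compactly supported family of half-densities on the fibres of $\cX$. Integration over $T$ against $\chi^{-1}$ gives vectors $\psi_t\in\cH$ for $t>0$, and $\psi_0\in L^2(X_0)_\chi$. All limits below are taken as $t\downarrow0$.

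\begin{lem}\label{L:norm}
We have $\|\psi_t\|\to\|\psi_0\|$. For families on inequivalent degenerations, $\langle\psi_t,\psi'_t\rangle\to0$.
\end{lem}

\begin{proof}
Restrict the valuations to $X/T\times\C^\times$. If the restrictions differ, the supports are eventually disjoint. Otherwise both degenerations are, modulo $T$, \'etale over one model. By a partition of unity it suffices to compare two local analytic sections over this model. They differ by a meromorphic map to $T$.

Suppose that the $Z$-component of this map has no pole along $t=0$. Then the two sheets differ by a twist. Within one degeneration the twist is trivial, since a nontrivial twist changes the valuation. These terms converge to $\|\psi_0\|^2$.

Suppose that it has a pole, with leading term $t^{-k}\phi$. Its polar part is $\C^\times$-invariant, so $\phi$ has nonzero weight and is not constant. As $\chi|_Z\ne1$, the term is an oscillatory integral, and it tends to zero.
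\end{proof}

Let $\beta$ be a cocharacter of $C$, and put $a_t=\beta(t)$. Let $\g=\bigoplus\g_j$ be the grading by $\beta$. Let $U$, $L$ and $U^-$ be the connected groups with Lie algebras $\fu=\g_{>0}$, $\g_0$ and $\g_{<0}$. Put
\[
Q=LU,\qquad d=\sum_{j\ge1}\dim\g_{\ge j}.
\]
We identify $T_y^*X$ with $\g_y^\perp$. Call $\xi\in\g^*$ \emph{$\beta$-regular} if $\xi|_\fu=0$, if $\xi|_\ft=d\chi$, and if $\xi([\cdot,\cdot])$ pairs $\g_j$ and $\g_{-j}$ perfectly for all $j\neq0$.

Consider the points of $M$ whose moment is $\beta$-regular and fixed by $\beta$. At these points $\mu$ is transversal to $\g_0^*$. They therefore form a symplectic submanifold of dimension $\dim M-2\dim U$, and each of its components has dense $G$-saturation. Its product with $U$ is the set of all points with $\beta$-regular moment. Let $S_\beta(X)$ be the union of the components on which $\langle\mu,\beta\rangle$ is not constant.

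For a degeneration, let $S^\flat(X_0)$ be the union of the components of $S_\beta(X_0)$ that are fixed pointwise by the subgroup $\{(a_c,c)\}$ of $G\times\C^\times$. We call $\cX$ \emph{adapted} to $\beta$ if $S^\flat(X_0)\ne\emptyset$.

\begin{lem}\label{L:lattice}
Let $Y\subset X$ be irreducible and $Q$-stable. Suppose that its generic points $y$ carry $\beta$-regular covectors, and that $\langle\xi,\beta\rangle$ is not constant on them. The order in $t$, pulled back by
\[
G\times Y\times\C^\times\to X\times\C^\times,\qquad(g,y,t)\mapsto(ga_ty,t),
\]
defines a degeneration $\cX$. Put
\[
s_+=\sum_{j\ge1}\dim\g_{\ge j}y,\qquad s_-=\sum_{j\ge1}\codim(T_yY+\g_{>-j}y).
\]
\begin{enumerate}
\item[\rm(1)] We have $s_++s_-\ge d$. Equality implies $\codim Y=\dim\fu_y$.
\item[\rm(2)] If $\codim Y=\dim\fu_y$, then $\cX$ is adapted, and $a_tm$ converges to a point of $S^\flat(X_0)$ for generic $\beta$-regular $m$ over $Y$.
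\end{enumerate}
\end{lem}

\begin{proof}
The valuation is divisorial and invariant, and it takes the value one on $t$. Blowing up its centre repeatedly gives an equivariant model $\cX$. The map $G\times Y\times\C\to\cX$ is smooth at $(g,y,0)$ for generic $y$ and all $g$. So the relative tangent bundle along the arc $a_ty$, translated by $a_t^{-1}$, is the lattice
\begin{equation}\label{E:Gamma}
\Gamma=\bigoplus_{j\ge1}t^{-j}\g_{\ge j}y\ \oplus\ \prod_{j\ge0}t^j(T_yY+\g_{\ge-j}y)\ \subset\ T_yX((t)).
\end{equation}
The part of degree zero of the tangent space $\Gamma/t\Gamma$ of $X_0$ is $T_yY/\fu y$.

The group $G_y\cap TU$ is unipotent, since $T$ is central and acts freely. Its Lie algebra lies in $\fu$, because it is killed by a $\beta$-regular covector. Thus $\ft$ injects into $T_yY/\fu y$. The generic stabilizer of $T$ on $X_0$ is then a finite group. It fixes $X_0$ pointwise and fixes $t$, so it is trivial. Hence $\cX$ is a degeneration.

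(1) Let $\xi$ be $\beta$-regular at $y$, and let $\zeta\in\g_{\ge j}\cap\g_y$ with $j\ge1$. The covector $\zeta\cdot\xi$ kills $\g_{>-j}y$. It also kills $T_yY$, because $\fu_y$ acts trivially on $T_yY/\fu y$ for generic $y$. By regularity, $\zeta\mapsto\zeta\cdot\xi$ is injective. Thus
\[
\dim\g_{\ge j}-\dim\g_{\ge j}y\le\codim(T_yY+\g_{>-j}y).
\]
Summing over $j$ gives the inequality. The term $j=1$ gives the assertion about equality.

(2) A covector that kills $\fu$ is integral on $\Gamma$. So $a_tm$ converges, and the limit is a fixed point of $\{(a_c,c)\}$ with $\beta$-regular moment. By the description of $\Gamma/t\Gamma$, these limits form a family of dimension
\[
2(\dim Y/T-\dim\fu y)=\dim M-2\dim U .
\]
They are therefore dense in a component of $S_\beta(X_0)$.
\end{proof}

\begin{prop}\label{P:classical}
Up to equivalence there are finitely many degenerations adapted to $\beta$. The map $m\mapsto\lim a_tm$ is an $L$-equivariant isomorphism from a dense open subset of $S_\beta(X)$ onto the disjoint union of their sets $S^\flat(X_0)$. It preserves $\mu$, and it preserves the characters $\chi_m$ on the stabilizers in $L$.
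\end{prop}

\begin{proof}
Let $\cX$ be adapted. The cross-sections of its fibres form a smooth family over $\C$. In this family $S^\flat(X_0)$ is a fixed divisor of $\{(a_c,c)\}$, with normal weight one. By the Bia\l ynicki-Birula theorem its attracting set is open, and is isomorphic to $S^\flat(X_0)\times\C$. The fibre at $t=1$ is the required open subset of $S_\beta(X)$. The moment is constant along the arcs, and the characters agree by continuity.

Fix a component of $S^\flat(X_0)$. After a twist, the underlying arcs $a_tx$ converge in $\cX$ itself. The valuation is then the order along a generic arc $ga_tx$. So a component of $S_\beta(X)$ belongs to at most one equivalence class.

Conversely, a component of $U\cdot S_\beta(X)$ dominates a $Q$-stable subvariety $Y$. Over the generic points of $Y$ it consists of all the $\beta$-regular covectors. Its dimension is $\dim M-\dim U$, which gives $\codim Y=\dim\fu_y$. Now apply Lemma \ref{L:lattice} (2).
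\end{proof}

In particular, if $\cX$ is adapted, then $X$ and $X_0$ have the same affine space $\Lambda$ up to $W$, and $\Lambda_0\neq0$.

\subsection{Spectrum at infinity}

\begin{prop}\label{P:descent}
Let $\nu\ne0$ be a rational weight that vanishes on $\ft$, and let the cocharacter $\beta$ be a positive multiple of $\nu$. Let $\cH'\ne0$ be a subrepresentation of $\cH$. Suppose that almost every $\pi$ in $\cH'$ has a parameter $(\lambda,\lambda')$ such that
\[
\RE\langle\lambda+\lambda',\beta\rangle\le0\quad\text{and}\quad r(\lambda)=\nu,
\]
for some $\Q$-linear map $r\colon\C\to\Q$ with $r(1)=0$, applied to the coordinates of $\lambda$. Then there are a degeneration adapted to $\beta$, a family $\psi$ on it, and a vector $w\in\cH'$ such that
\begin{equation}\label{E:lower}
\liminf\bigl|\langle\psi_t,\ t^{2i\langle\IM\lambda,\beta\rangle}w\rangle\bigr|>0 .
\end{equation}
\end{prop}

\begin{proof}
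We may assume that $\cH'=\int^\oplus\pi\,d\pi$ is multiplicity-free. The projection onto $\cH'$ is given by nonzero continuous equivariant maps $f\mapsto f_\pi$ from $C_c^\infty(X)$ to the smooth vectors of $\pi$ \cite[\S1]{Be}.

\emph{Step 1: a distribution on $X$.} Choose $B$ so that $\nu$ is dominant. Roots not orthogonal to $\nu$ are not integral for $\lambda$. By Fact \ref{F:sub}, we may therefore assume that $(\lambda,\lambda')$ is the exponent of a $B$-eigenfunctional on $\sigma$, where $\pi=\sigma\otimes\omega$.

Choose a $B$-stable Lagrangian $V_+\supset V_{>0}$, and multiply this functional by the $V_+$-invariant functional on $\omega$. We obtain an eigenfunctional $\ell$ on $\pi$ for the solvable group $\hat B=BV_+Z$. It is $U$-invariant, and
\begin{equation}\label{E:ell}
\ell(a_tv)=t^{\,d+\langle\lambda+\lambda',\beta\rangle}\ell(v).
\end{equation}
Consider the nonzero distribution $\Xi(f)=\ell(f_\pi)$.

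Stratify $X$ by smooth irreducible $Q$-stable subvarieties on which the dimension of the $U$-orbits is constant. By Noetherian induction we may assume that every $Q$-orbit in a stratum meets the dense open subset where the generic statements used below hold. Order the strata so that each initial union is open. Let $Y$ be the first stratum that meets the support of $\Xi$, and let $X'$ be the union of the strata up to $Y$.

\emph{Step 2: $Y$ satisfies the hypothesis of Lemma \ref{L:lattice}.} Refine $Y$ into smooth $\hat B$-stable strata of constant orbit dimension. Take the first of these that meets the support, and a point $y$ in the support of the top transversal symbol of $\Xi$ along it. Let $\kappa\in\hat{\mathfrak b}^*$ be the complex linear part of the eigencharacter of $\Xi$.

Extend $\zeta\in\hat{\mathfrak b}_y$ to a local section of the stabilizers. This section acts on the top symbol without differentiating it, through the isotropy representation. Hence $\kappa(\zeta)$ is an eigenvalue of $\zeta$ on a symmetric power of the normal space, twisted by half-densities. This is Bruhat's argument. It shows that $\kappa$ vanishes on the nilpotent elements of $\hat{\mathfrak b}_y$, and is rational on the cocharacters of $\hat B_y$.

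It follows that $\nu$ kills $\hat{\mathfrak b}_y$. So does $\kappa-\kappa_0$, for a suitable rational weight $\kappa_0$ that vanishes on $\ft$. For every $c\in\C$, the form $\kappa-\kappa_0+c\nu$ therefore extends to a covector at $y$. The semisimple part of this covector is $\lambda+c\nu$, up to a fixed rational shift. For large $c$ the covector is $\beta$-regular, and its value on $\beta$ varies with $c$. The covectors that kill $\fu$ form a bundle over $Y$, so the same holds at generic points. Let $\cX$ be the degeneration attached to $Y$.

\emph{Step 3: a matrix coefficient.} For $u\in U^-$, put $u_t=a_t^{-1}ua_t$, which tends to $1$. If $g=nlu\in ULU^-$, then \eqref{E:ell} gives
\begin{equation}\label{E:coef}
t^{-d}\,\Xi(ga_tf)=t^{\langle\lambda+\lambda',\beta\rangle}\,\Xi(lu_tf).
\end{equation}
There are a generic point $(u_0,y_0)$ of $U^-\times Y$, an element $l_0\in L$, and a function $f\in C_c^\infty(X')$ supported close to $y_0$, such that $\Xi(l_0f)\ne0$. Choose nonnegative $\phi,k\in C_c^\infty(G)$ of integral one, supported close to $l_0u_0$ and to $1$ respectively. Define $w_\pi\in\pi$ by
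\[
\langle v,w_\pi\rangle=\int_G\phi(g)\,\ell(gv)\,dg .
\]
The right side of \eqref{E:coef} depends only on the germ of $f$ along $u_t^{-1}Y$. Let $f_t$ be any smooth cut-off of $f$ that equals $f$ near these sets, for all $u$ in the relevant neighbourhood of $u_0$. Put
\[
F_t=t^{-d}\int_G k(g)\,ga_tf_t\,dg .
\]
Then
\begin{equation}\label{E:pair}
\langle(F_t)_\pi,w_\pi\rangle=t^{\langle\lambda+\lambda',\beta\rangle}(c_\pi+o(1)),\qquad c_\pi\ne0 .
\end{equation}

\emph{Step 4: the cut-off.} The map $(u,y,t)\mapsto(u_t^{-1}y,t)$ on $U^-\times Y\times\C^\times$ defines a second divisorial valuation. Let $\cN\to\C$ be a smooth model for it. At generic points of the central fibre, the map $\cN\to X$ is regular, and the maps
\[
U^-\times Y\times\C\to\cN
\qquad\text{and}\qquad
\Theta\colon G\times\cN\to\cX,\quad(g,x,t)\mapsto(ga_tx,t),
\]
are smooth.

Along the arc $u_t^{-1}y$, the relative tangent lattice of $\cN$ is the translate by $u_t^{-1}$ of the part $\Gamma_{\ge0}$ of \eqref{E:Gamma} of nonnegative degree. The lengths of $T_yX[[t]]/\Gamma_{\ge0}$ and of $\Gamma/\Gamma_{\ge0}$ are $s_-$ and $s_+$. Hence the fibrewise Jacobians of $\cN\to X$ and of $\Theta(g,\cdot)$ are $t^{s_-}$ and $t^{s_+}$, up to units.

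Choose a function in $C_c^\infty(\cN)$, supported where these statements hold, and equal to one near the image of a compact neighbourhood of $(u_0,y_0,0)$. Let $f_t$ be its product with $f$. If the supports in Step 3 were chosen small enough, this is an admissible cut-off.

In coordinates on $\cN$, the half-density $f_t$ is $t^{s_-}$ times a smooth family. The pull-back by $\Theta(g,\cdot)$ of a smooth family on $\cX$ is $t^{s_+}$ times a smooth family. Integration along the fibres of the submersion $\Theta$ therefore gives
\[
F_t=t^{s_++s_--d}\,\psi_t ,
\]
for a smooth compactly supported family $\psi$ on $\cX$.

\emph{Step 5.} The choices of $Y,f,\phi,k$ can be made from countable sets. So we can fix them on a set of $\pi$ of finite positive measure, on which $\|w_\pi\|$ is bounded and \eqref{E:pair} holds uniformly. Let $w$ have components $w_\pi$ on this set, with the phases adjusted so that $c_\pi>0$. Since $\RE\langle\lambda+\lambda',\beta\rangle\le0$, we get \eqref{E:lower} with $F_t$ in place of $\psi_t$.

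By Lemma \ref{L:norm} the vectors $\psi_t$ are bounded, and by Lemma \ref{L:lattice} (1) we have $s_++s_-\ge d$. So $s_++s_-=d$. Thus $F_t=\psi_t$, and $\cX$ is adapted by Lemma \ref{L:lattice}.
\end{proof}

\subsection{Proof of Theorem A}\label{S:proofA}

We prove Proposition \ref{P:J} by induction on $\dim X/T$, for all $G$ at once. By Lemma \ref{L:orbits}, and induction from a subgroup of finite index, we may assume that $X=G/H$ is connected. The two preceding subsections are applied to $G^\circ$.

The group $A=H\cap N$ maps isomorphically onto an isotropic subspace of $V$. Put $V'=A^\perp/A$, and let $P$ be the image of $HT$ in $R$. By the Stone--von Neumann theorem, the multiplicity space of $\omega$ in $\Ind_{AZ}^N\chi$ is a Heisenberg representation for $V'$. Hence
\begin{equation}\label{E:weil}
\cH\simeq(\Ind_P^R\rho)\otimes\omega ,
\end{equation}
where $\rho$ is of Weil type for $V'$. Correspondingly, $M$ is the product of $V$ and the symplectic induction of $V'$ from $P$ to $R$.

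Let $\mathbb F$ be the $\Q$-span of $1$ and the coordinates of $d\chi$ on the torus of $T$. Only countably many $\pi$ have all the coordinates of $\lambda$ in $\mathbb F$. For any other $\pi$ there is an $r$ that vanishes on $\mathbb F$ and satisfies $r(\lambda)\ne0$. After possibly changing its sign, $r$ meets the conditions of Proposition \ref{P:descent}. There are only countably many $\nu$. We conclude:

\begin{quote}
$(*)$ A nonzero $G^\circ$-subrepresentation of $\cH$ contains either an irreducible representation, or a subrepresentation to which Proposition \ref{P:descent} applies.
\end{quote}

\emph{Step 1: the case $\Lambda_0=0$.} Here there are no adapted degenerations. By $(*)$, $\cH$ contains an irreducible representation of $G^\circ$, so Proposition \ref{P:virial} applies to $P^\circ$. Thus $P^\circ$ is parabolic and $V'=V'_{\rm st}\oplus V'_0$, where $V'_{\rm st}$ is a sum of standard modules and $P^\circ$ acts trivially on $V'_0$.

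Suppose first that $V_0'=0$. The Levi subgroup has a dense orbit in $V'_{\rm st}$, which is a finite cover of a nilpotent orbit. By Lusztig--Spaltenstein induction, $M$ has a dense orbit. So $(HT,\chi)$ is itself a polarization of the datum of a generic point, and \eqref{E:main} holds with a single term. By \eqref{E:weil}, the infinitesimal character is $\lambda(m)$ plus that of a product of trivial and Weil representations of the simple Levi factors. These shifts form the set $F$.

In general, let $H_1\subset H$ be the kernel of the action on $V'_0$. The Weil representation of $V'_0$ is an infinite multiple of the regular representation of the finite group $H/H_1$, because coherent states at distant generic points have almost orthogonal translates. Enlarge $H_1T$ by a Lagrangian subspace of $V'_0$. This gives a polarization of the kind just treated, and $\cH$ is an infinite multiple of the representation that it induces. All generic points of $M$ have its datum, and $M/G$ is non-atomic. So \eqref{E:main} holds again.

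This description also shows the converse: if $\cH$ contains an irreducible representation of $G^\circ$, then $\lambda(m)$ is constant. From now on we assume $\Lambda_0\neq0$, so there is no such subrepresentation.

\emph{Step 2: absolute continuity.} Let $\cX$ be adapted to some $\beta$. On $S^\flat(X_0)$ the element $c\in\C^\times$ acts as $a_c^{-1}$, which fixes the moment. In particular, $\C^\times$ acts nontrivially on $X_0/T$. Decompose $L^2(X_0)_\chi$ under $\C^\times$. The induction hypothesis applies to each term, with $T\times\C^\times$, divided by a finite kernel, in place of $T$.

Since $\C^\times$ acts through $G^\circ_{\mu(m)}$, the integral orbits for all the characters of $\C^\times$ together are exactly the integral $G^\circ$-orbits of $M(X_0)$. The data and polarizations differ only by the factor $\C^\times$. Hence
\begin{equation}\label{E:X0}
\text{Proposition \ref{P:J} holds for }X_0 .
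\end{equation}
This remains true for any group between $G^\circ$ and $G$ that acts on $\cX$.

Let $\cH'$ be as in Proposition \ref{P:descent}, with orthogonal projection $\Pi'$. Take the weak limit of $t^{-2i\langle\IM\lambda,\beta\rangle}\Pi'\psi_t$ along an ultrafilter. By Lemma \ref{L:norm} this defines a bounded intertwiner $L^2(X_0)_\chi\to\cH'$, and by \eqref{E:lower} it is nonzero. So by $(*)$, $\cH$ is generated by the images of such intertwiners.

By \eqref{E:X0} and Proposition \ref{P:classical}, the infinitesimal characters in $\cH$ and in each $L^2(X_0)_\chi$ are therefore distributed absolutely continuously on
\[
\cI=\{\lambda\in W\Lambda:\ 2\RE\lambda\text{ is a character of }C\}+F .
\]
This is a locally finite union of translates of the real spaces $iw\Lambda_0$, $w\in W$.

\emph{Step 3: wave operators.} Write $\eta=\IM\lambda$. Take a ball $\Omega\subset\IM\Lambda$ such that every element of $N_R(C)$ either fixes $\Omega$ pointwise or moves it off itself. Up to a null set, countably many such balls with disjoint saturations account for all values of $\eta$. So it suffices to treat the parts of $\cH$ and $M$ that lie over one of them.

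Fix a rational $\nu\neq0$ in $\Lambda_0$, with a corresponding cocharacter $\beta$. A subscript $\Omega$ denotes the part where $\eta\in W\Omega$. On this part we regard $\eta$ as a point of $\Omega$.

Let $\cX$ be adapted to $\beta$. Let $\theta$ be the generator of the action of $\mathbb R_{>0}\subset\C^\times$, normalized by $t\partial_t\psi_t=i(\theta\psi)_t$. The Hamiltonian of $\{(a_c,c)\}$ is locally constant on $S^\flat(X_0)$, and $G^\circ S^\flat(X_0)$ is dense. So \eqref{E:X0} gives a finite decomposition
\[
L^2(X_0)_{\chi,\Omega}=\bigoplus_e\cH_e ,
\]
where $\theta$ acts on $\cH_e$ by an affine function $e(\eta)=2\langle\eta,w\beta\rangle+c$. We claim that there are equivariant isometries $J_e\colon\cH_e\to\cH_\Omega$ such that
\begin{equation}\label{E:wave}
(\psi_t)_\Omega=\sum_e t^{ie(\eta)}J_e(\psi_0)_e+o(1).
\end{equation}

Indeed, consider
\[
b(x)=\prod_{w,w',c}\bigl(x-\langle w\lambda+w'\lambda',\beta\rangle-ic\bigr).
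\]
Its coefficients lie in the centre of the enveloping algebra of the real group $R^\circ$, acting on the factor $\sigma$. They are differential operators along the $G$-orbits. The operator $b(i\theta)$ vanishes on $L^2(X_0)_\chi$. Hence $\|b(t\partial_t)\psi_t\|=O(t)$.

Outside a closed null subset of $\cI$, every point has a neighbourhood with the following property. Each difference of two roots of $b$, and the real part of each root, is there either identically zero or bounded away from zero. Let $\Pi$ be the spectral projection of a small ball in such a neighbourhood. In the variable $\log t$, the vector $\Pi\psi_t$ is a bounded solution of an ordinary differential equation with bounded commuting coefficients and an exponentially small right side. Variation of constants gives
\[
\Pi\psi_t=\sum_e t^{ie}\psi_e+o(1),
\]
where $ie$ runs over the distinct purely imaginary roots.

By Lemma \ref{L:norm}, the matrix coefficients of $\psi_t$ converge to those of $\psi_0$. The infinitesimal character is continuous on the unitary dual, so the spectral measures converge weakly. The limit measure is absolutely continuous, and so $\|\Pi\psi_t\|\to\|\Pi\psi_0\|$. Averaging in $\log t$ gives $\sum\|\psi_e\|^2=\|\Pi\psi_0\|^2$.

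The map $\psi_0\mapsto\psi_e$ is equivariant and takes $\theta$ to $e$. This proves \eqref{E:wave} on the ball. By weak convergence, finitely many disjoint such balls carry all but an arbitrarily small part of the limiting mass. The claim follows.

\emph{Step 4: completeness.} Call $e$ \emph{outgoing} if $e(\eta)-2\langle\eta,\beta\rangle$ is constant. We show that
\begin{equation}\label{E:complete}
\cH_\Omega=\bigoplus_{\cX}\ \bigoplus_{e\text{ outgoing}}J_e\cH_e ,
\end{equation}
where $\cX$ runs over the equivalence classes of adapted degenerations.

Take $x\in\cH_e$ and $x'\in\cH_{e'}$ in two different summands. Since $e-e'$ is constant, the number $|\langle t^{ie}J_ex,t^{ie'}J_{e'}x'\rangle|$ does not depend on $t$. Approximate $x$ and $x'$ by vectors $\psi_0$ and $\psi'_0$. Then \eqref{E:wave} and Lemma \ref{L:norm} show that this number is zero. So the sum is orthogonal.

Suppose that its orthogonal complement $\cH'$ in $\cH_\Omega$ is nonzero. Take parameters with $\IM\lambda=\IM\lambda'=\eta\in\Omega$. Then $\lambda'=-w\bar\lambda$ for some $w$ that fixes $\eta$, and hence fixes $\beta$. So $\RE\langle\lambda+\lambda',\beta\rangle=0$.

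By Step 2, for almost every $\pi$ the coordinates of $\lambda$ along $i\Lambda_0$ are linearly independent over $\Q$ modulo any prescribed countable subspace of $\C$. Hence $r(\lambda)=\nu$ for some $r$ with $r(1)=0$. Proposition \ref{P:descent} now gives \eqref{E:lower}, with $w\in\cH'$.

Insert \eqref{E:wave} into \eqref{E:lower}. The outgoing terms vanish by the choice of $\cH'$. The other terms tend to zero by Step 2 and the Riemann--Lebesgue lemma. This contradiction proves \eqref{E:complete}.

\emph{Step 5: comparison of orbits.} The centralizer of a point of $\Omega$ centralizes $\beta$. So every $G^\circ$-orbit over $\Omega$ meets $S_\beta(X)$ in a single $L$-orbit with $\eta$ conjugate into $\Omega$ under $L$. At these points the stabilizer of the moment lies in $L$. The same holds for $X_0$.

On a component of $S_\beta(X_0)$, the function $e$ is outgoing exactly when the Hamiltonian of $\{(a_c,c)\}$ is constant, that is, when the component lies in $S^\flat(X_0)$. Proposition \ref{P:classical} thus identifies the generic orbits of $M$ over $\Omega$ with the outgoing orbits of the spaces $M(X_0)$. The identification preserves integrality, data and measure classes. So \eqref{E:X0} and \eqref{E:complete} give Proposition \ref{P:J} when $G$ is connected.

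In general, $G$ permutes the triples $(W\Omega,\beta,\cX)$ conjugate to those above. Both \eqref{E:wave} and the map $m\mapsto\lim a_tm$ are canonical, so they are compatible with this action. Apply \eqref{E:X0} to the stabilizer of a triple, and induce to $G$. This completes the proof of Proposition \ref{P:J}, and of Theorem \ref{T:A}. \qed

\subsection{Proof of Theorem B and of the corollaries}

\begin{proof}[Proof of Theorem \ref{T:B}]
Apply Lemma \ref{L:mackey} to a polarization $(D,\delta)$. The group $D$ has a dense orbit in $\Phi$, through $\phi=\xi|_\fa$. So $\Ind_D^G\delta$ is induced from a polarization in $G_\phi$, of a datum that depends only on the original datum. The Pukanszky condition is preserved. By Mackey's theorem, the irreducible representations of $G$ over $G\cdot\phi$ correspond bijectively to those of $G_\phi$ over $\phi$. The same holds for coadjoint orbits. We are thus reduced to the setting (J).

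There $M$ has a dense orbit, so we are in Step 1 of Section \ref{S:proofA}, with $V_0'=0$. The representation \eqref{E:weil} is parabolically induced from one of finite length. This gives (1). Its infinitesimal character lies in $\lambda+F$, and only finitely many orbits have a given semisimple part. This gives (2).

If there is a Pukanszky polarization, the corresponding orbit of $R$ is semisimple. For every polarization we then have $V'=0$, and $P$ is the product of the image of $S$ and the unipotent radical of an $S$-stable parabolic subgroup. The character $\rho$ is determined by $\sigma$. After a generic twist of $\rho$, the standard intertwining operators identify the representations induced from any two such $P$. Their distribution characters therefore agree, and by continuity they agree without the twist. Unitary representations of finite length with the same character are equivalent. This gives (3).
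\end{proof}

\begin{proof}[Proof of Corollaries \ref{C:C} and \ref{C:D}]
The phase space of $(G/D,\delta)$ contains $\widetilde\cO$ as a dense open subset. Corollary \ref{C:C} is Theorem \ref{T:A} for $G/D$ as an $H$-space, for $G'/D$ where $G'\supset G$, and for $G/D_1\times G/D_2$. Each orbit of components is treated separately. Collecting equal terms by Theorem \ref{T:B} (3) gives the formula of Corollary \ref{C:D}.

Now let $G$ and $H$ be connected reductive, and let $\cO^G$ be semisimple. Semisimple orbits have connected stabilizers, and parabolic subgroups give Pukanszky polarizations of their data. So it suffices to show that $\PR(\xi)$ is semisimple for generic $\xi\in\cO^G$.

The variety $\cO^G$ is smooth and affine, and its tangent bundle has an invariant nondegenerate quadratic form. By Luna's theorem \cite{Lu}, generic $H$-orbits on such a variety are closed. So $\h_\xi$ is reductive for generic $\xi$. Moreover, $\h_\xi$ is the annihilator of the tangent space of $\PR(\cO^G)$ at $\PR(\xi)$.

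Generic points of $\PR(\cO^G)$ lie in one Jordan class. That tangent space is therefore contained in the sum of $[\h,\PR(\xi)]$ and the centre of the centralizer of the semisimple part of $\PR(\xi)$. The nilpotent part of $\PR(\xi)$ is orthogonal to both. It is thus a central nilpotent element of the reductive algebra $\h_\xi$, and so it is zero.
\end{proof}

\section{Examples and limits of the correspondence}

We close with examples which show that the two adjustments made in the introduction are necessary.

\begin{exm}
Let $G=\mathrm{SL}(2,\C)$ act diagonally on a product of two nonzero semisimple orbits. There is one $G$-orbit over each generic coadjoint orbit, and its stabilizer is $\{\pm1\}$. It is integral exactly when the central characters match. Corollary \ref{C:D} becomes Naimark's theorem \cite{Na}: the tensor product of two unitary principal series contains the principal series of one parity, each once. So $n_\intg$ cannot be replaced by $n$.
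\end{exm}

\begin{exm}
Let $G=R\ltimes N$, with $N$ Heisenberg and $R\subset\Sp(V)$ reductive. Let $H=RZ$, with $\chi$ nontrivial on $Z$ and trivial on $R$. Then
\[
\Ind_H^G\chi=\bar\omega|_R\otimes\omega\qquad\text{and}\qquad M=V\times V .
\]
For $R=\Sp(V)$, the dense orbit in $M$ is a double cover of a coadjoint orbit, and the representation has two constituents. So covers cannot be avoided. For general $R$, Theorem \ref{T:A} decomposes the restriction of the Weil representation to $R$ over the integral $R$-orbits in $V$.
\end{exm}

Our results do not cover every irreducible unitary representation. We say nothing about the restriction of complementary series, or of representations attached to non-polarizable orbits other than those reached through the Weil representation. Independence of the polarization is proved only under the hypothesis of Theorem \ref{T:B} (3). What Theorem \ref{T:A} does show is that the representations induced from polarizations form a closed class: their restrictions, inductions and tensor products decompose into representations of the same kind.

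\end{document}
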